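\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\kb}{\mathcal{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Brauer groups and normal crossings]{The Brauer group of K\"ahler threefolds with normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\geq2$ we construct a compact K\"ahler threefold $X$ with simple normal crossings on which a torsion class in $H^2(X,\ko_X^*)$ is represented by an Azumaya algebra if and only if its order is prime to $N$. There are infinitely many other classes, and they do not even admit a twisted perfect complex of non-zero rank. The threefold is a cycle of four $\PP^1$-bundles over complex tori. The obstruction is the monodromy of this cycle, a commensuration of infinite order. Arbitrarily small deformations of $X$ are projective and satisfy $\Br=\Br'$.
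\end{abstract}

\maketitle

The Brauer group $\Br(X)$ of a compact complex space classifies Azumaya algebras up to Morita equivalence. It is a subgroup of the cohomological Brauer group $\Br'(X):=H^2(X,\ko_X^*)_{\rm tor}$, and Grothendieck's problem \cite{GB} reads:
\begin{center}
\emph{Is every class in $\Br'(X)$ represented by an Azumaya algebra?}
\end{center}
The following results, for complex spaces and for schemes, form the background of this note.

\medskip

$\bullet$ The answer is positive for projective schemes with arbitrary singularities. This is a theorem of Gabber, see \cite{dJ}.

$\bullet$ It is positive for complex tori, by Elencwajg and Narasimhan \cite{EN}, and for torsors under abelian schemes over a base with an ample line bundle, by Gallardo, Hernandez, and Mathur \cite{GHM}.

$\bullet$ Huybrechts and Schr\"oer \cite{HS} settled the case of analytic K3 surfaces. They construct an Azumaya algebra on a projective deformation and carry it back along a twistor line.

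$\bullet$ Schr\"oer \cite{Sch} gave a sufficient condition in terms of $\pi_1$ and $\pi_2$, which requires $\pi_1$ to be good in the sense of Serre. He also treated Hopf manifolds and all smooth compact surfaces with $b_1\neq1$.

$\bullet$ The answer is negative for a non-separated surface, by Edidin, Hassett, Kresch, and Vistoli \cite{EHKV}.

\medskip

The first three items suggest that Gabber's theorem should extend to compact K\"ahler spaces, or at least to those with projective small deformations. We show that it does not, even when the only singularities are ordinary double crossings $xy=0$. In our examples both groups can be determined completely.

\begin{theorem}\label{Main}
Let $N\geq2$. There exists a connected compact K\"ahler space $X$ of dimension three, consisting of four smooth components that meet transversally along four disjoint smooth surfaces, with the following properties.

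{\rm i)} The group $\Br'(X)$ is an extension of $(\QQ/\ZZ)^4$ by a group of order $4N-1$.

{\rm ii)} Every class in $\Br'(X)$ of order prime to $N$ is contained in $\Br(X)$.

{\rm iii)} If the order of $\alpha\in\Br'(X)$ is not prime to $N$, then every $\alpha$-twisted perfect complex on $X$ has rank zero.

In particular,
$$\Br'(X)/\Br(X)\cong\bigoplus_{p|N}(\QQ_p/\ZZ_p)^4.$$
\end{theorem}

Products with projective spaces give such examples in every dimension $\geq3$. Part iii) is stronger than the absence of an Azumaya algebra, because the obstruction persists when vector bundles are replaced by complexes. The obstruction is global, for $\Br=\Br'$ holds on each component of $X$. It is also not topological, for $X$ is a limit of projective threefolds homeomorphic to it (Prop.\ \ref{projective}).

Two known ideas enter the construction. The fundamental group of $X$ is one of the commensurating HNN-extensions of Leary and Minasyan \cite{LM}. Their condition for such a group to be ${\rm CAT}(0)$, namely that the commensuration preserves a Euclidean metric, is what makes $X$ K\"ahler. The scarcity of coherent sheaves on non-algebraic tori was exploited by Voisin \cite{Voisin}, who also used tori with imaginary quadratic multiplication, and was studied by Verbitsky \cite{Verbitsky}.

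The singularities of $X$ are essential for the proof. We do not decide the question for smooth compact K\"ahler manifolds, and we explain at the end why the method does not reach them.

\section{Recollection: twisted sheaves}

For twisted sheaves we refer to \cite{Cal}. Once a cocycle representing $\alpha\in H^2(X,\ko_X^*)$ is chosen, one has the category of $\alpha$-twisted sheaves. Another choice gives an equivalent category, the equivalence being the tensor product with a twisted line bundle. If $F$ and $F'$ are $\alpha$-twisted vector bundles, then $F\otimes F'^*$ is untwisted. A class lies in $\Br(X)$ if and only if it admits a twisted vector bundle $F$ of positive rank, and $\End(F)$ is then the corresponding Azumaya algebra.

A complex of twisted sheaves is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of free sheaves of finite rank. The alternating sum of these ranks is locally constant and is called the \emph{rank} of the complex. Restrictions of complexes are always derived.

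If $f:X'\to X$ is a finite \'etale cover with $f^*\alpha=0$, then $\alpha\in\Br(X)$. Indeed, one takes the direct image of an $f^*\alpha$-twisted line bundle.

\begin{lemma}\label{bundle}
Let $q:Y\to B$ be a $\PP^1$-bundle over a connected compact complex manifold, and let $D\subset Y$ be a section. Then $\Pic(Y)=q^*\Pic(B)\oplus\ZZ\cdot\ko(D)$, and $q^*:\Br'(B)\to\Br'(Y)$ is bijective.
\end{lemma}

\proof
The first statement is standard. By Leray--Hirsch, $H^2(Y,\mu_n)$ is generated by $q^*H^2(B,\mu_n)$ and ${\rm c}_1(\ko(D))$. So the Kummer sequence shows that $q^*$ is surjective. Restriction to $D$ shows that it is injective.
\qed

\bigskip

For $b\in H^2(X,\QQ)$ let $\exp(b)\in\Br'(X)$ be its image under the map induced by $\QQ\to\ko_X^*$, $t\mapsto e^{2\pi it}$. For a complex torus $A$ the group $H^3(A,\ZZ)$ is torsion free, and the exponential sequence gives
\begin{equation}\label{BrTorus}
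\exp:\ H^2(A,\QQ)\big/\big(H^2(A,\ZZ)+\NS(A)_\QQ\big)\ \cong\ \Br'(A).
\end{equation}
Hence the multiplication map $[m]:A\to A$ acts on $\Br'(A)$ as $m^2$.

\section{Recollection: tori without curves}

In this section $A=V/\Lambda$ is a two-dimensional complex torus that contains no curves, and $\beta\in\Br'(A)$. Tori isogenous to $A$ contain no curves either. We include proofs of the facts that are needed later.

A coherent $\beta$-twisted sheaf of rank zero has finite support. Consider the quotient of the category of all coherent $\beta$-twisted sheaves by these. In the quotient every sheaf is isomorphic to its double dual, which is a vector bundle. By Hartogs' theorem, the morphisms between vector bundles are the usual ones. Every object has finite length, bounded by its rank. The simple objects are the \emph{irreducible} bundles, i.e.\ the non-zero bundles without subsheaves of intermediate rank. A non-zero map between irreducible bundles is an isomorphism, and every endomorphism of an irreducible bundle is a scalar.

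We write $G(A,\beta)$ for the Grothendieck group of the quotient category. By the Jordan--H\"older theorem it is the free abelian group on the isomorphism classes of irreducible bundles. A twisted perfect complex $E$ has a class
$$[E]=\sum(-1)^i[\mathcal{H}^i(E)]\in G(A,\beta)$$
of rank $\rk(E)$. Tensor products, duals, and pull-backs under isogenies are defined on these groups. We write $x\sim x'$ if $x'=x\otimes M$ for some twisted line bundle $M$.

\begin{lemma}\label{homotopy}
Let $E$ be a perfect complex on $A\times\PP^1$, twisted by a torsion class, and let $E_z$ be its restriction to $A\times\{z\}$. Then $[E_0]\sim[E_1]$.
\end{lemma}

\proof
By Lemma \ref{bundle} we may tensor $E$ with a twisted line bundle and assume that the cocycle is a pull-back under $q:A\times\PP^1\to A$. Apply $Rq_*$ to the exact triangle $E(-1)\to E\to E_z$. The direct images are coherent by Grauert's theorem, and $[E_z]=[Rq_*E]-[Rq_*E(-1)]$ does not depend on $z$.
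\qed

\bigskip

Let $F$ be irreducible and let $f:A'\to A$ be an isogeny. The translates under $\ker(f)$ of an irreducible subsheaf of $f^*F$ generate a subsheaf that descends to $A$ and hence has full rank. Thus $f^*F$ is a direct sum of irreducible bundles which are translates of each other.

Call a bundle \emph{strongly irreducible} if its pull-back under every isogeny is irreducible. It is enough to test this on the isogenies $[m]$. The number of summands of $[m]^*F$ is at most $\rk(F)$. So for sufficiently divisible $m$ they are all strongly irreducible, and their common rank does not depend on $m$.

\begin{definition}
An irreducible twisted bundle $F$ is called \emph{elementary} if this common rank is one.
\end{definition}

If $F$ is elementary, then so are all summands of $f^*F$. If it is not, then none of them is.

\begin{lemma}\label{strong}
Let $F$ be a strongly irreducible $\beta$-twisted bundle.

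{\rm i)} The algebra $\End(F)$ has no non-trivial automorphism.

{\rm ii)} If $\rk(F)\geq2$, then ${\rm c}_2(\End(F))\neq0$.
\end{lemma}

\proof
Both assertions can be checked after an isogeny, so we may assume that $F$ is untwisted. Let $L$ be a line bundle and $\sigma:F\otimes L\to F$ a non-zero map. Then $\sigma$ is an isomorphism, and taking determinants shows that $L$ is torsion. After an isogeny that trivializes $L$, the map $\sigma$ is an endomorphism of an irreducible bundle and hence a scalar. Therefore every map $L\to\End(F)$ takes values in the scalars.

By Skolem--Noether, every automorphism of $\End(F)$ is conjugation by such a $\sigma$. This proves i).

The bundle $F$ is stable for every K\"ahler metric, so it is Hermite--Einstein \cite{UY}. Then the trace free part $\End_0(F)$ is Hermite--Einstein as well, and it has ${\rm c}_1=0$. If also ${\rm c}_2=0$, it is unitary flat \cite[Ch.\ IV, \S4]{Kob}. Since $\Lambda$ is abelian, it is then a direct sum of line bundles. By the first paragraph this forces $\End_0(F)=0$.
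\qed

\bigskip

We identify $H^2(A,\QQ)$ with the space of alternating forms on $\Lambda_\QQ$. A torsion line bundle $L$ corresponds to a character $\chi_L$ of $\Lambda$ of finite order. We extend $\chi_L$ continuously to the profinite completion $\hat\Lambda=\prod_p\Lambda\otimes\ZZ_p$.

\begin{lemma}\label{elementary}
Let $F$ be an elementary $\beta$-twisted bundle of rank $r$.

{\rm i)} There are $m>0$ and a twisted line bundle $M$ with $[m]^*F\cong M^{\oplus r}$.

{\rm ii)} There is a class $b_F\in H^2(A,\QQ)$ with $\exp(b_F)=\beta$ such that $F\otimes L_\mu\cong F$ for all $\mu\in\Lambda$. Here $L_\mu$ is the torsion line bundle with character $e^{2\pi i\,b_F(\,\cdot\,,\mu)}$.
\end{lemma}

\proof
For some $n$ the bundle $[n]^*F$ is a sum of translates $t_a^*M_0$, $a\in A[n]$, of one twisted line bundle $M_0$. The map $a\mapsto t_a^*M_0\otimes M_0^*$ is a $1$-cocycle of $A[n]$ with values in $\Pic(A)$. Translations act trivially on the torsion free group $\NS(A)$, so the values lie in $\Pic^0(A)$. They act trivially on $\Pic^0(A)$ too, so the cocycle is a homomorphism and its values are $n$-torsion. Hence i) holds with $m=n^2$.

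In particular $[m]^*\End(F)\cong{\rm M}_r(\ko_A)$. All automorphisms of this algebra are constant, so $\End(F)$ is the flat algebra associated with a homomorphism $\rho:\Lambda\to{\rm PGL}_r(\CC)$ with finite image. Choose lifts $\tilde\rho(\lambda)\in{\rm GL}_r(\CC)$. Their commutators are scalars, and they define an alternating pairing on $\Lambda$ with values in the roots of unity. This pairing is the obstruction class of $\rho$ in $H^2(\Lambda,\CC^*)={\rm Hom}(\bigwedge^2\Lambda,\CC^*)$, and its image in $H^2(A,\ko_A^*)$ is $\pm\beta$, the sign depending on conventions. So we may write it as $e^{\pm2\pi i\,b_F}$ with $\exp(b_F)=\beta$.

The matrix $\tilde\rho(\mu)$ is an eigenvector for conjugation by $\rho(\Lambda)$. It spans a subbundle $L_\mu^{\pm1}\subset\End(F)$ whose non-zero elements are invertible. This gives ii).
\qed

\bigskip

For a class $y\in G(A,0)$ let $n_L(y)$ be the coefficient of the line bundle $L$ in $y$. Define
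$$\tau(y,\lambda):=\sum_{L\ {\rm torsion}}n_L(y)\,\chi_L(\lambda),\qquad\lambda\in\hat\Lambda.$$
This is additive in $y$ and locally constant in $\lambda$. For a torsion line bundle $L$ one has
\begin{equation}\label{twist}
\tau(y\otimes L,\lambda)=\chi_L(\lambda)\,\tau(y,\lambda).
\end{equation}

\begin{lemma}\label{trace}
For every isogeny $f:A\to A$ one has $\tau(f^*y,\lambda)=\tau(y,f\lambda)$.
\end{lemma}

\proof
We may assume that $y=[S]$ with $S$ irreducible. The formula is clear if $S$ is a torsion line bundle. Otherwise the right hand side vanishes, and we have to show that no torsion line bundle $L$ is a summand of $f^*S$. Such a summand would give a non-zero map $S\to f_*L$. This is impossible, because $f_*L$ is a direct sum of torsion line bundles.
\qed

\section{Construction}\label{Construction}

Fix $N\geq2$ and a root $\theta\in\CC$ of $t^2-t+N$. Thus $\theta+\bar\theta=1$ and $\theta\bar\theta=N$. Consider the lattice $\Lambda:=\ZZ[\theta]^2$ in $V:=\CC^2$, and choose a decomposition $V=V_+\oplus V_-$ into two complex lines. Let $J$ be the complex structure on $V$ which is $i$ on $V_+$ and $-i$ on $V_-$, and let
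$$T:=(V,J)/\Lambda.$$
Multiplication by $\theta$ and by $\bar\theta$ commutes with $J$ and defines endomorphisms $\varphi$ and $\psi$ of $T$. They satisfy
$$\varphi+\psi=1,\qquad\varphi\psi=N,\qquad\ker(\varphi)\cong\ker(\psi)\cong(\ZZ/N\ZZ)^2.$$
There are $J$-linear coordinates $z,w$ with $\varphi(z,w)=(\theta z,\bar\theta w)$ and $\psi(z,w)=(\bar\theta z,\theta w)$. They give a decomposition
$$H^2(T,\QQ)=H\oplus W,\qquad H:=\ker(\varphi^*-N),\qquad W:={\rm im}(\varphi^*-N).$$
The space $H_\CC$ is spanned by $dz\wedge d\bar z$, $dw\wedge d\bar w$, $dz\wedge dw$, and $d\bar z\wedge d\bar w$. On it $\varphi^*=\psi^*=N$. It contains the K\"ahler form $\omega:=i(dz\wedge d\bar z+dw\wedge d\bar w)$. The space $W_\CC$ is spanned by $dz\wedge d\bar w$ and $d\bar z\wedge dw$. On these two forms $\varphi^*$ has the eigenvalues $\theta^2,\bar\theta^2$ and $\psi^*$ has the eigenvalues $\bar\theta^2,\theta^2$.

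\begin{lemma}
If $(V_+,V_-)$ is very general, then $\NS(T)_\QQ=W$ and $T$ contains no curves.
\end{lemma}

\proof
All classes in $W$ are of type $(1,1)$. The space $H$ does not depend on $V_\pm$. Its elements are imaginary parts of hermitian forms $h$ on $\CC^2$, and ${\rm Im}(h)$ is $J$-invariant if and only if $h(V_+,V_-)=0$. For $h\neq0$ this is a closed and nowhere dense condition on $(V_+,V_-)$, and $H$ is countable. This proves the first assertion. The second follows from $\omega\wedge W=0$.
\qed

\bigskip

We fix such a torus $T$. By (\ref{BrTorus}) one has $\Br'(T)=\exp(H)\cong(\QQ/\ZZ)^4$.

The components of $X$ are holomorphic versions of mapping cylinders. Let $f:A\to B$ be an isogeny of two-dimensional tori with kernel $C\cong\ZZ/N\ZZ$, and choose an isomorphism $\epsilon:C\cong\mu_N$. Let $C$ act freely on $A\times\PP^1$ by $(a,s)\mapsto(a+c,\epsilon(c)s)$. The quotient
$$Y(f):=(A\times\PP^1)/C$$
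is a $\PP^1$-bundle $q:Y(f)\to B$. The images of $A\times\{1\}$, $A\times\{0\}$, and $A\times\{\infty\}$ are disjoint smooth divisors
$$D_1(f)=A,\qquad D_0(f)=B,\qquad D_\infty(f)\cong B.$$
The restriction of $q$ to $D_1(f)$ is $f$, and the other two divisors are sections.

Now factor $\varphi$ and $\psi$ into isogenies with cyclic kernels of order $N$:
$$\varphi:\ T'\stackrel{u_1}{\longrightarrow}T_u\stackrel{u_2}{\longrightarrow}T,\qquad\qquad
\psi:\ T'\stackrel{v_1}{\longrightarrow}T_v\stackrel{v_2}{\longrightarrow}T.$$
Here $T'$ denotes a second copy of $T$. Let $X$ be obtained from the disjoint union of $Y(u_1)$, $Y(u_2)$, $Y(v_1)$, and $Y(v_2)$ by gluing transversally along
$$\begin{array}{ll}
D_1(u_1)=T'=D_1(v_1),\qquad&D_0(u_1)=T_u=D_1(u_2),\\
D_0(v_1)=T_v=D_1(v_2),\qquad&D_0(u_2)=T=D_0(v_2).
\end{array}$$
Thus a holomorphic function on an open subset of $X$ is a collection of holomorphic functions on the components that agree along the four double surfaces $T',T_u,T_v,T$. The space $X$ has simple normal crossings and its dual graph is a square.

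\begin{lemma}
The space $X$ is K\"ahler.
\end{lemma}

\proof
Endow $T$, $T_u$, $T_v$, and $T'$ with the K\"ahler forms $\omega$, $u_2^*\omega$, $v_2^*\omega$, and $N\omega$. As $\varphi^*\omega=\psi^*\omega=N\omega$, each of the four isogenies $f:A\to B$ is a local isometry. The sum of the form on $A$ and the Fubini--Study form descends to a K\"ahler form on $Y(f)$.

Near a point of a double surface, $X$ is $U\times\{xy=0\}\subset U\times\Delta^2$, where $U$ is open in the surface. On both branches the metric is a product with the same factor $U$. Let $h$ be a potential on $U$, and let $h_1(x)$ and $h_2(y)$ be potentials on the two discs that vanish at the origin. Then $h+h_1+h_2$ is strictly plurisubharmonic on $U\times\Delta^2$ and restricts to a potential on either branch. The difference of two such functions is continuous on $X$ and pluriharmonic on each branch, so it is locally the real part of a holomorphic function on $X$.
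\qed

\section{Proof}

We first compute $\Br'(X)$ and construct Azumaya algebras for the classes of order prime to $N$. For the other classes the idea is to restrict a twisted complex to $T\subset X$ and to transport its class to $T'$ along the two sides of the square. One finds that $\varphi$ and $\psi$ have the same effect on this class. For a prime $p|N$, however, $\varphi\psi^{-1}$ contracts one half of $\Lambda\otimes\ZZ_p$, and this turns out to be incompatible with a twist of order divisible by $p$.

\begin{proposition}\label{cohomological}
The restriction map $\Br'(X)\to\Br'(T)$ is surjective. Its kernel is $\NS(T')/(\varphi^*-\psi^*)\NS(T)$, a group of order $4N-1$.
\end{proposition}

\proof
Let $b\in H$. Take the class $q^*b$ on $Y(u_2)$ and on $Y(v_2)$, the class $q^*u_2^*b$ on $Y(u_1)$, and the class $q^*v_2^*b$ on $Y(v_1)$. Since $\varphi^*b=\psi^*b$, they agree on all double surfaces. By Mayer--Vietoris they come from a class $\tilde b\in H^2(X,\QQ)$, and $\exp(\tilde b)$ restricts to $\exp(b)$. This proves surjectivity.

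Suppose that $\alpha\in\Br'(X)$ vanishes on $T$. By Lemma \ref{bundle} it vanishes on $Y(u_2)$ and $Y(v_2)$, hence on $T_u$ and $T_v$, and hence on all four components. Consider the exact sequence
$$1\to\ko_X^*\to\bigoplus\ko_Y^*\to\bigoplus\ko_D^*\to1,$$
where $Y$ runs through the components and $D$ through the double surfaces. It identifies the group of classes in $H^2(X,\ko_X^*)$ that vanish on all components with the cokernel of $\bigoplus\Pic(Y)\to\bigoplus\Pic(D)$. The bundles $\ko(D_\infty(f))$ are trivial on the double surfaces. So by Lemma \ref{bundle} this is the cokernel of the map, written additively,
$$(L_1,L_2,M_1,M_2)\mapsto\big(u_1^*L_1-v_1^*M_1,\ L_1-u_2^*L_2,\ M_1-v_2^*M_2,\ L_2-M_2\big),$$
where $L_1\in\Pic(T_u)$, $M_1\in\Pic(T_v)$, and $L_2,M_2\in\Pic(T)$. Eliminating the last three entries leaves the cokernel of $\varphi^*-\psi^*:\Pic(T)\to\Pic(T')$.

On $\Pic^0$ this map is dual to the isogeny $\varphi-\psi$, so it is surjective. On $\NS(T)_\CC=W_\CC$ it has the eigenvalues $\pm(\theta^2-\bar\theta^2)=\pm(\theta-\bar\theta)$, so its determinant is $4N-1$.
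\qed

\begin{proposition}\label{positive}
If the order of $\alpha\in\Br'(X)$ is prime to $N$, then $\alpha\in\Br(X)$.
\end{proposition}

\proof
Choose $n>0$ with $n\alpha=0$ and $n\equiv1$ modulo $N$. The map $(a,s)\mapsto(na,s)$ on $A\times\PP^1$ commutes with the action of $C$. It induces a finite \'etale endomorphism of each $Y(f)$. The divisors $D_0(f)$ and $D_1(f)$ are their own preimages, and on them the endomorphism is $[n]$. So these maps glue to a finite \'etale cover $\nu:X\to X$.

The restriction of $\nu^*\alpha$ to $T$ is $n^2\alpha|_T=0$. Hence $\nu^*\alpha$ lies in the kernel described in Proposition \ref{cohomological}. This kernel is a quotient of $\NS(T')$, so $\nu^*$ acts on it as $n^2$. Therefore $\nu^*\nu^*\alpha=0$, and $\alpha\in\Br(X)$.
\qed

\bigskip

The next proposition is the main step.

\begin{proposition}\label{key}
Let $\beta\in\Br'(T)$ be a class whose order is not prime to $N$. If $x\in G(T,\beta)$ satisfies $\varphi^*x\sim\psi^*x$, then $\rk(x)=0$.
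\end{proposition}

\proof
Write $x=x_{\rm el}+x'$, where $x_{\rm el}$ is a linear combination of elementary bundles and $x'$ a linear combination of the other irreducible bundles. Pull-back under isogenies and tensor product with twisted line bundles respect this decomposition. So $x_{\rm el}$ and $x'$ both satisfy the hypothesis, and we treat them separately.

\medskip

\emph{Step 1: $\rk(x')=0$.}
For sufficiently divisible $m$ we have $[m]^*x'=\sum n_j[F_j]$, where the $F_j$ are strongly irreducible of rank $\geq2$. Let $\mathcal S$ be the set of isomorphism classes of algebras $\End(F)$ on $T$, with $F$ any strongly irreducible twisted bundle of rank $\geq2$. Put
$$\xi:=\sum n_j[\End(F_j)]\in\ZZ[\mathcal S].$$
Passing to endomorphism algebras removes the twisted line bundle, so $\varphi^*\xi=\psi^*\xi$. It suffices to prove that $\xi=0$.

By Lemma \ref{strong} i), an isomorphism between two algebras in $\mathcal S$ is unique if it exists. This has two consequences for an isogeny $f:T\to T$. First, any isomorphism $f^*\ka\cong f^*\ka'$ is compatible with the descent data, so $f^*:\mathcal S\to\mathcal S$ is injective. Second, an algebra in $\mathcal S$ that is isomorphic to all its translates under $\ker(f)$ descends along $f$, because the cocycle condition is automatic.

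Suppose that the support $S\subset\mathcal S$ of $\xi$ is not empty. By injectivity, $\varphi^*S=\psi^*S$, and there is a permutation $\sigma$ of the finite set $S$ with $\varphi^*\ka\cong\psi^*\sigma(\ka)$. Fix $\ka\in S$ and let $k$ be a positive multiple of the order of $\sigma$. As $\varphi$ and $\psi$ commute, we obtain
$$(\varphi^k)^*\ka\cong(\psi^k)^*\ka.$$
The isomorphism class of this algebra is invariant under translation by $\ker(\varphi^k)$ and by $\ker(\psi^k)$. Both groups have order $N^{2k}$, and they intersect trivially because $\varphi+\psi=1$. Hence they generate $T[N^k]$, and $(\varphi^k)^*\ka\cong[N^k]^*\kb$ for some Azumaya algebra $\kb$. Comparing second Chern numbers gives
$$N^{2k}\,{\rm c}_2(\ka)=N^{4k}\,{\rm c}_2(\kb).$$
So the integer ${\rm c}_2(\ka)$ is divisible by $N^{2k}$ for arbitrarily large $k$, and therefore vanishes. This contradicts Lemma \ref{strong} ii).

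\medskip

\emph{Step 2: $\rk(x_{\rm el})=0$.}
Write $x_{\rm el}=\sum n_i[F_i]$ with $F_i$ elementary of rank $r_i$, and consider the untwisted class
$$y:=\sum_{i,j}n_in_j\,[F_i\otimes F_j^*]\in G(T,0).$$
The twisted line bundle cancels again, so $\varphi^*y=\psi^*y$. By Lemma \ref{trace}, the locally constant function $g(\lambda):=\tau(y,\lambda)$ on $\hat\Lambda$ satisfies
\begin{equation}\label{invariance}
g(\varphi\lambda)=g(\psi\lambda).
\end{equation}

We first compute $g(0)$. By Lemma \ref{elementary} i) there is an $m$ with $[m]^*F_i\cong M_i^{\oplus r_i}$ for all $i$. Call $i$ and $j$ equivalent if $M_i\otimes M_j^*$ is a torsion line bundle. Lemma \ref{trace}, applied to $[m]$, shows that $\tau([F_i\otimes F_j^*],0)$ equals $r_ir_j$ if $i$ and $j$ are equivalent and vanishes otherwise. Summing over the equivalence classes $I$, we get
\begin{equation}\label{squares}
g(0)=\sum_I\Big(\sum_{i\in I}n_ir_i\Big)^2.
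\end{equation}
Hence it is enough to show that $g(0)=0$.

Let $p$ be a prime that divides both $N$ and the order of $\beta$. By Hensel's lemma the polynomial $t^2-t+N$ has a root $a\in p\ZZ_p$, and its second root $1-a$ is a unit. Accordingly,
$$\Lambda\otimes\ZZ_p=\Lambda'\oplus\Lambda'',$$
where both summands have rank two and $\varphi$ acts as $a$ on $\Lambda'$ and as $1-a$ on $\Lambda''$. Then $\psi$ acts as $1-a$ on $\Lambda'$. For $\lambda\in\Lambda'\subset\hat\Lambda$, equation (\ref{invariance}) gives $g(\lambda)=g\big(a^k(1-a)^{-k}\lambda\big)$ for all $k\geq0$. Letting $k\to\infty$, we find
\begin{equation}\label{constant}
g(\lambda)=g(0)\qquad\text{for all }\lambda\in\Lambda'.
\end{equation}

It remains to find a zero of $g$ in $\Lambda'$. In the decomposition
$$H^2(T,\ZZ_p)=\textstyle\bigwedge^2\Lambda'^*\oplus(\Lambda'^*\otimes\Lambda''^*)\oplus\bigwedge^2\Lambda''^*$$
the map $\varphi^*$ has the three distinct eigenvalues $a^2$, $N$, and $(1-a)^2$. So the middle summand spans $H\otimes\QQ_p$, and the two outer summands span $W\otimes\QQ_p$. Write $\beta=\exp(b)$ with $b\in H$. The $p$-primary component of $\beta$ is non-trivial, so $b\notin H^2(T,\ZZ_p)$. Thus there are $\lambda\in\Lambda'$ and $\mu\in\Lambda''$ with $b(\lambda,\mu)\notin\ZZ_p$.

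Let $b_i:=b_{F_i}$ be as in Lemma \ref{elementary} ii). By (\ref{BrTorus}) we have $b_i-b\in H^2(T,\ZZ)+W$, and the forms in $W$ vanish on $\Lambda'\times\Lambda''$. Hence $b_i(\lambda,\mu)\notin\ZZ_p$ for every $i$. This remains true if $\mu$ is replaced by an element $\mu_0\in\Lambda$ that is $p$-adically close to it. So for every $i$, Lemma \ref{elementary} ii) provides a torsion line bundle $L_i$ with
$$F_i\otimes L_i\cong F_i\qquad\text{and}\qquad\chi_{L_i}(\lambda)\neq1.$$
By (\ref{twist}) this forces $\tau([F_i\otimes F_j^*],\lambda)=0$ for all $i$ and $j$. Hence $g(\lambda)=0$. Now (\ref{constant}) and (\ref{squares}) give $\sum n_ir_i=0$.
\qed

\bigskip

{\bf End of the proof of Theorem \ref{Main}.}
Parts i) and ii) are Propositions \ref{cohomological} and \ref{positive}. Let $\alpha\in\Br'(X)$ be a class whose order is not prime to $N$. Since $4N-1$ is prime to $N$, the order of $\beta:=\alpha|_T$ is not prime to $N$ either.

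Let $E$ be an $\alpha$-twisted perfect complex on $X$, and let $f:A\to B$ be one of the four isogenies. The pull-back of $E$ under $A\times\PP^1\to Y(f)\subset X$ restricts to $E|_{D_1(f)}$ on $A\times\{1\}$ and to $f^*(E|_{D_0(f)})$ on $A\times\{0\}$. By Lemma \ref{homotopy},
$$[E|_{D_1(f)}]\sim f^*[E|_{D_0(f)}].$$
Applying this to $u_1,u_2$ and to $v_1,v_2$, we obtain for $x:=[E|_T]\in G(T,\beta)$ that
$$\varphi^*x\sim[E|_{T'}]\sim\psi^*x.$$
Proposition \ref{key} gives $\rk(E)=\rk(x)=0$, which is iii).

In particular, $\alpha$ admits no twisted vector bundle of positive rank. So $\Br(X)$ is exactly the subgroup of classes of order prime to $N$, and the formula for $\Br'(X)/\Br(X)$ follows from i).
\qed

\section{Further comments}

{\bf 1.} The gluing in Section \ref{Construction} makes sense for every pair $(V_+,V_-)$. Varying the pair deforms $X$ without changing its topology or its singularities.

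\begin{proposition}\label{projective}
If $V_+$ and $V_-$ are spanned by vectors of $\Lambda$, then the resulting threefold is projective and satisfies $\Br=\Br'$. Such pairs are dense.
\end{proposition}

\proof
Density is clear. For such a pair, $T$ is isogenous to the product of the two elliptic curves defined by $V_+$ and $V_-$. After rescaling $z$ and $w$ we may assume that $\omega={\rm c}_1(L)$ for an ample line bundle $L$. We have $\varphi^*\omega=\psi^*\omega$, and $\varphi^*-\psi^*$ is surjective on $\Pic^0$. So $L$ can be chosen with $\varphi^*L\cong\psi^*L$.

Each component $Y(f)$ maps to $T$ by the composite of $q$ and an isogeny. For $k\gg0$ the pull-back of $L^k$, tensored with $\ko(D_\infty(f))$, is ample on $Y(f)$. These four line bundles have isomorphic restrictions to the double surfaces, so they glue to an ample line bundle. Now apply Gabber's theorem \cite{dJ} and the comparison of algebraic and analytic Brauer groups \cite[\S1]{Sch}.
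\qed

\bigskip

Thus the first half of the strategy of \cite{HS} works for $X$: every class $\exp(\tilde b)$ is represented by an Azumaya algebra on projective deformations arbitrarily close to $X$. What fails is the way back.

\bigskip

{\bf 2.} The bundle $Y(f)$ has the same fundamental group as its base. So van Kampen's theorem gives
$$\pi_1(X)=\big\langle\,\Lambda,\ t\ \big|\ t\,(\varphi\lambda)\,t^{-1}=\psi\lambda\ \text{ for all }\lambda\in\Lambda\,\big\rangle.$$
This is the Leary--Minasyan group of the rotation $\psi\varphi^{-1}$, which has infinite order. Step 2 of Proposition \ref{key} is modelled on the character theory of projective representations of this group. Step 1 shows that all other holomorphic bundles can be ignored. By Proposition \ref{projective}, the absence of curves in $T$ cannot be dispensed with.

\bigskip

{\bf 3.} Let us explain why the method gives nothing for manifolds. The classes in Theorem \ref{Main} become trivial on a finite cover, namely on an \'etale cover of the normalization of $X$. Suppose now that $Z$ is a connected compact complex manifold and that $\alpha\in\Br'(Z)$ becomes trivial on a normal finite cover $f:Z'\to Z$. The direct image of a twisted line bundle is then a coherent twisted sheaf of positive rank, and it is perfect because $Z$ is smooth. So there is no obstruction of the kind found here.

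More is true. If $Z'$ carries a Cohen--Macaulay sheaf with full support, then its direct image is locally free by the Auslander--Buchsbaum formula, and hence $\alpha\in\Br(Z)$. A smooth counterexample that is split by a finite cover therefore needs a cover without any such sheaf. Local examples of this phenomenon have been found only recently \cite{Anghel,OpenAI}. We do not know whether they lead to a compact K\"ahler manifold with $\Br\neq\Br'$.

{\footnotesize
\begin{thebibliography}{mm}

\bibitem{Anghel}
C.\ Anghel, \emph{Polarized varieties without arithmetically Cohen--Macaulay bundles and section rings without graded maximal Cohen--Macaulay modules in characteristic zero.}
arXiv:2609.15589.

\bibitem{Cal}
A.\ C\u ald\u araru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds.}
Ph.D.\ thesis, Cornell University (2000).

\bibitem{EHKV}
D.\ Edidin, B.\ Hassett, A.\ Kresch, A.\ Vistoli, \emph{Brauer groups and quotient stacks.}
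Amer.\ J.\ Math.\ 123 (2001), 761--777.

\bibitem{EN}
G.\ Elencwajg, M.\ S.\ Narasimhan, \emph{Projective bundles on a complex torus.}
J.\ Reine Angew.\ Math.\ 340 (1983), 1--5.

\bibitem{GHM}
F.\ Gallardo, F.\ Hernandez, S.\ Mathur, \emph{Azumaya algebras on abelian torsors.}
arXiv:2612.35676.

\bibitem{GB}
A.\ Grothendieck, \emph{Le groupe de Brauer I--III.}
In: Dix expos\'es sur la cohomologie des sch\'emas. North-Holland, Amsterdam (1968).

\bibitem{HS}
D.\ Huybrechts, S.\ Schr\"oer, \emph{The Brauer group of analytic K3 surfaces.}
Int.\ Math.\ Res.\ Not.\ (2003), no.\ 50, 2687--2698.

\bibitem{dJ}
A.\ J.\ de Jong, \emph{A result of Gabber.} Preprint.
See also J.-L.\ Colliot-Th\'el\`ene, A.\ Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer (2021), Thm.\ 4.2.1.

\bibitem{Kob}
S.\ Kobayashi, \emph{Differential geometry of complex vector bundles.}
Princeton University Press (1987).

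\bibitem{LM}
I.\ Leary, A.\ Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity.}
Geom.\ Topol.\ 25 (2021), 1819--1860.

\bibitem{OpenAI}
OpenAI, \emph{A complete local domain without a small Cohen--Macaulay module.}
Preprint (2026), {\tt github.com/openai/math}.

\bibitem{Sch}
S.\ Schr\"oer, \emph{Topological methods for complex-analytic Brauer groups.}
Topology 44 (2005), 875--894.

\bibitem{UY}
K.\ Uhlenbeck, S.-T.\ Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles.}
Comm.\ Pure Appl.\ Math.\ 39 (1986), S257--S293.

\bibitem{Verbitsky}
M.\ Verbitsky, \emph{Coherent sheaves on general K3 surfaces and tori.}
Pure Appl.\ Math.\ Q.\ 4 (2008), 651--714.

\bibitem{Voisin}
C.\ Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties.}
Int.\ Math.\ Res.\ Not.\ (2002), no.\ 20, 1057--1075.

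\end{thebibliography}}

\end{document}
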